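\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{introcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\BO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sm}{\mathrm{sm}}
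\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{The Gauss map for theta divisors with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a theta divisor with isolated singularities on a principally polarized abelian variety of dimension $g\geq 3$ has Gauss degree at least $g!/(16g^2)$. Nothing is assumed about the type of the singularities or about the abelian variety, and the bound is optimal up to the factor $16g^2$. It follows that for $g\geq 13$, a theta divisor whose Gauss degree is at most that of a Jacobian has a positive-dimensional singular locus. The inequality extends to all ample divisors with isolated log canonical singularities.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(A,\Theta)\in\mathcal{A}_g$ be a complex principally polarized abelian variety (ppav) of dimension $g$. Translating the conormal lines of $\Theta$ to the origin defines the Gauss map
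\[ \GG_\Theta:\Theta\dashrightarrow \PP^{g-1}\,. \]
Its degree drops when $\Theta$ acquires singularities, and Codogni, Grushevsky and Sernesi \cite{CGS} proposed it as an approach to the Schottky problem. Most of what is known about it comes from explicit families:
\begin{itemize}
\item It is $g!$ exactly when $\Theta$ is smooth, and $0$ exactly when $(A,\Theta)$ is decomposable.
\item It is $b_{g-1}:=\binom{2g-2}{g-1}$ for non-hyperelliptic Jacobians and $2^{g-1}$ for hyperelliptic ones.
\item Verra \cite{Verra} computed it for a general Prym variety.
\item Podelski \cite{Pod} computed it for all bielliptic Prym varieties. He found non-Jacobians of degree $b_{g-1}$, and examples whose degree has order $\sqrt{g}\,2^g$.
\end{itemize}
The published lower bounds that we know of are much smaller. For an indecomposable ppav with $g\geq 3$ the degree is at least $4$ by \cite{CGS}, and at least $g$ by the bound of Alzati and Pirola on the degree of irrationality \cite{AP}. We know of nothing better in the literature even when the singularities are isolated. In that case
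\begin{equation}\label{eq:class}
\deg\GG_\Theta=g!-\sum_{x\in\Sing(\Theta)}\big(\mu^{(g)}(x)+\mu^{(g-1)}(x)\big)\,,
\end{equation}
where $\mu^{(i)}(x)$ is the Milnor number of a general $i$-dimensional linear section through $x$. Podelski \cite{Pod} asks which values this sum takes when $g=5$, and in every dimension the first question is how close it can come to $g!$. The ten nodes of Varley's fourfold use up $20$ of the available $24$. A single ordinary point of multiplicity $m$ contributes $m(m-1)^{g-1}$, which reaches $g!$ for $m$ near $g/e$, and the multiplicity bounds of \cite{CGS} and \cite{MP} stop at this same size.

Our main result is that isolated singularities never lower the degree by more than a quadratic factor:

\begin{maintheorem}[\ref{thm:main}]\label{mt:main}
Let $g\geq 3$ and let $(A,\Theta)\in\mathcal{A}_g$ be such that $\Theta$ has isolated singularities. Then
\[ \frac{g!}{16g^2}\leq \deg\GG_\Theta\leq g!\,. \]
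More generally, if $X$ is an ample divisor with isolated log canonical singularities on an abelian variety of dimension $g\geq 3$, then $\deg\GG_X\geq X^g/(16g^2)$.
\end{maintheorem}

\begin{remark}
Jacobians show that the hypothesis of isolated singularities cannot be dropped. The constant is too large to give information on the list of degrees for $g=5$. We also do not determine the least Gauss degree when the singular locus has positive dimension.
\end{remark}

Consider the Gauss loci and the Andreotti--Mayer loci
\begin{align*}
\GG_d&:=\{(A,\Theta)\in\mathcal{A}_g\mid \deg\GG_\Theta\leq d\}\,,\\
\mathcal{N}_k&:=\{(A,\Theta)\in\mathcal{A}_g\mid\dim\Sing(\Theta)\geq k\}\,.
\end{align*}
The Jacobian locus is a component of $\GG_{b_{g-1}}$ by Codogni and Kr\"amer \cite{CK}, and a second component is found in \cite{Pod}. Both are components of $\mathcal{N}_{g-4}$. These results concern neighborhoods of known families, whereas Theorem \ref{mt:main} constrains the whole locus:

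\begin{introcorollary}[\ref{cor:loci}]
We have $\GG_{b_{g-1}}\subset\mathcal{N}_1$ for $g\geq 13$, and $\GG_{2^{g-1}}\subset\mathcal{N}_1$ for $g\geq 9$. For every constant $C$, we have $\GG_{C^g}\subset \mathcal{N}_1$ when $g$ is large.
\end{introcorollary}

\begin{introcorollary}[\ref{cor:bounded}]
For fixed $d$, the pairs $(A,X)$ as in Theorem \ref{mt:main} with $\deg\GG_X\leq d$, in all dimensions $g\geq3$ together, form a bounded family.
\end{introcorollary}

Theorem \ref{mt:main} follows from two inequalities. The first bounds the sectional Milnor numbers from above by the Gauss degree. It allows arbitrary further singularities, so it applies to every indecomposable ppav.

\begin{maintheorem}[\ref{thm:miyaoka}]\label{mt:miyaoka}
Let $X$ be an integral ample divisor on an abelian variety of dimension $g\geq 3$, and let $\Sigma$ be the set of its isolated singular points. Then
\[ \sum_{x\in\Sigma}\mu^{(g-1)}(x)\leq 4\deg\GG_X\,. \]
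In particular, if $\Sigma=\Sing(X)$ then $\deg\GG_X\leq|\chi_{\mathrm{top}}(X)|\leq 5\deg\GG_X$.
\end{maintheorem}

The second bounds the self-intersection of $X$ by its Euler characteristic.

\begin{maintheorem}[\ref{thm:hodge}]\label{mt:hodge}
Let $X$ be as in Theorem \ref{mt:main} and put $N:=2\lfloor g/2\rfloor$. Then
\[ X^g+(g-3)\deg\GG_X\leq 3N^2\,|\chi_{\mathrm{top}}(X)|+\sum_{x\in \Sing(X)}\big(\mu^{(g-1)}(x)+\mu^{(g-2)}(x)\big)\,. \]
\end{maintheorem}

For Theorem \ref{mt:miyaoka}, we apply Miyaoka's inequality for subsheaves of the logarithmic cotangent bundle to a polar surface of $X$. This follows the way in which singularities of surfaces and of curves on surfaces are bounded in \cite{Miy84}, \cite{Langer} and \cite{Miy08}. For projective hypersurfaces, Huh \cite{Huh} bounds the sectional Milnor number of a single point by the polar degree, using other methods.

For Theorem \ref{mt:hodge}, we project $X$ to $\PP^2$ and show that each cusp of the discriminant contributes $1/24$ to the degree of a Griffiths line bundle. All other singular points of the discriminant contribute non-negatively, so we never need to know what the singularities of $X$ look like. In weight zero this computation is the formula for the Hodge class on Hurwitz spaces of Kokotov, Korotkin and Zograf \cite{KKZ}, see also \cite{vdGK} and \cite{Chiodo}. For smooth varieties, the resulting inequality reflects the identity of Libgober and Wood \cite{LW}. Griffiths degrees of pencils of hypersurfaces are computed by Mordant \cite{Mor} and Park \cite{Park}. The error terms introduced by the projection are removed with Pardini's covering trick \cite{Pardini}.

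Section \ref{sec:surface} contains the proof of Theorem \ref{mt:miyaoka}. In Section \ref{sec:griffiths} we prove two estimates for variations of Hodge structure, which do not involve abelian varieties. In Section \ref{sec:degree} we deduce Theorem \ref{mt:hodge}, and then Theorem \ref{mt:main} and its corollaries. All varieties are complex.

\section{The polar surface}\label{sec:surface}

\subsection{The construction}\label{sec:construction}

Let $A$ be an abelian variety of dimension $g\geq3$. Put $V:=\HH^0(A,\Omega^1_A)$, and let $\PP V$ be the space of lines in $V$. Let $X\subset A$ be an integral ample divisor. Its stabilizer is finite, so the Gauss map $\GG_X:X\dashrightarrow\PP V$ is generically finite \cite[(4.14)]{GH}. We write $d:=\deg\GG_X$.

Let $\Sigma$ be the set of isolated singular points of $X$. Choose a resolution $\rho:Y\to X$ which is an isomorphism over $X_\sm$ and has the following properties:
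\begin{itemize}
\item The Gauss map extends to a morphism $\gamma:Y\to\PP V$.
\item For $x\in\Sigma$ we have $\mathfrak{m}_x\BO_Y=\BO_Y(-Z_x)$, where $Z_x$ is a divisor with simple normal crossing support.
\end{itemize}
Put $Z:=\sum_{x\in\Sigma} Z_x$ and $H:=\gamma^\ast\BO(1)$. Then $H$ is nef and $H^{g-1}=d$. The tautological subbundle $\BO_Y(-H)\subset V\otimes\BO_Y$ is the conormal bundle over $X_\sm$. Thus the pullback of $1$-forms $V\otimes\BO_Y\to\Omega^1_Y$ factors through the bundle
\[ Q:=(V\otimes\BO_Y)/\BO_Y(-H)\,,\qquad c(Q)=1+H+H^2+\cdots\,. \]

We use the following results of Teissier \cite{Tei73}, \cite{Tei82}. For $x\in\Sigma$ we have
\[ 1=\mu^{(0)}(x)\leq\mu^{(1)}(x)\leq\cdots\leq\mu^{(g)}(x)\,. \]
The multiplicities at $x$ of a general polar curve and of a general polar surface of $X$ are
\begin{equation}\label{eq:polar}
\begin{aligned}
Z_x\cdot H^{g-2}&=\mu^{(g-1)}(x)+\mu^{(g-2)}(x)\,,\\
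-Z_x^2\cdot H^{g-3}&=\mu^{(g-2)}(x)+\mu^{(g-3)}(x)\,.
\end{aligned}
\end{equation}
We abbreviate $\mu^{(i)}:=\sum_{x\in\Sigma}\mu^{(i)}(x)$. If $\Sigma=\Sing(X)$, then $d=X^g-\mu^{(g)}-\mu^{(g-1)}$ as in (\ref{eq:class}). Therefore
\begin{equation}\label{eq:euler}
(-1)^{g-1}\chi_{\mathrm{top}}(X)=X^g-\mu^{(g)}=d+\mu^{(g-1)}\,.
\end{equation}

\subsection{A bound on sectional Milnor numbers}

We need the following form of the Bogomolov--Miyaoka--Yau inequality, see \cite[Section 4, Remark 4.18]{Miy84} and \cite{Miy08}:

\begin{theorem}[Miyaoka]\label{thm:BMY}
Let $S$ be a smooth projective surface, $\Delta\subset S$ a reduced normal crossing divisor, and $F\subset\Omega^1_S(\log\Delta)$ a locally free subsheaf of rank $2$ with nef determinant. Then $c_1(F)^2\leq 3c_2(F)$.
\end{theorem}

\begin{theorem}\label{thm:miyaoka}
In the setting of Section \ref{sec:construction}, we have $\mu^{(g-1)}\leq 4d$.
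\end{theorem}

Together with (\ref{eq:euler}), this gives Theorem \ref{mt:miyaoka}.

\begin{proof}
Let $W\subset V$ be a general subspace of dimension $3$. By Bertini's theorem, $S:=\gamma^{-1}(\PP W)$ is a smooth irreducible surface. In this proof $H$ and $Z$ denote the restrictions to $S$. Consider the bundle
\[ F:=(W\otimes\BO_S)/\BO_S(-H)\,,\qquad c_1(F)=H\,,\qquad c_2(F)=H^2=d\,. \]

We first check that the pullback of forms $F\to\Omega^1_S$ is injective. Let $p\in X$ be general, with conormal line $\xi\subset V$. The differential of the Gauss map at $p$ is the second fundamental form
\[ \mathrm{II}:T_pX\to V/\xi=T_p^\vee X\,. \]
It is symmetric, and it is invertible because $\GG_X$ is generically finite. If $W\supset\xi$, then $T_pS=\mathrm{II}^{-1}(W/\xi)$. The pairing between $W/\xi$ and $T_pS$ is therefore the restriction of the quadratic form $\mathrm{II}^{-1}$ to the plane $W/\xi$. This restriction is non-degenerate for general $W$, which proves injectivity.

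Let $H+Z=P+R$ be the Zariski decomposition. Thus $P$ is nef, $R$ is effective, $P\cdot R=0$ and $R^2\leq0$. Put
\[ B:=\tfrac12(Z-R)\leq Z\,. \]
Choose a generically finite morphism $f:S'\to S$ from a smooth projective surface such that $f^\ast B$ is integral and $\Delta:=(f^\ast Z)_\red$ has normal crossings.

Near $x\in\Sigma$, every $\omega\in V$ is the differential of a function in $\mathfrak{m}_x$. On $S'$ this function is locally of the form $zu$, where $z$ is an equation of $f^\ast Z$ and $u$ is holomorphic. Hence
\[ \frac{f^\ast\omega}{z}=du+u\,\frac{dz}{z}\in\Omega^1_{S'}(\log\Delta)\,. \]
We obtain inclusions
\[ F':=f^\ast F\otimes\BO(f^\ast B)\subset f^\ast F\otimes\BO(f^\ast Z)\subset\Omega^1_{S'}(\log\Delta)\,. \]
The class $c_1(F')=f^\ast(H+2B)=f^\ast P$ is nef, and $c_2(F')=\deg f\cdot(d+H\cdot B+B^2)$. By Theorem \ref{thm:BMY} and the equality $(H+Z)\cdot R=R^2$, we have
\[ 0\leq 2d-H\cdot B-B^2=2d-\tfrac12H\cdot Z-\tfrac14Z^2+\tfrac14R^2\,. \]
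Using (\ref{eq:polar}), we conclude that
\[ 2d\geq\tfrac12H\cdot Z+\tfrac14Z^2=\tfrac12\mu^{(g-1)}+\tfrac14\big(\mu^{(g-2)}-\mu^{(g-3)}\big)\geq\tfrac12\mu^{(g-1)}\,.\qedhere \]
\end{proof}

\begin{remark}
Suppose that all singularities of $X$ are isolated and that $\mu^{(g)}\leq q\,\mu^{(g-1)}$. Then Theorem \ref{thm:miyaoka} already gives $d\geq X^g/(4q+5)$. However, the ratio $\mu^{(g)}/\mu^{(g-1)}$ is unbounded even among double points. The next two sections deal with this difficulty.
\end{remark}

\section{The Griffiths degree}\label{sec:griffiths}

\subsection{Preliminaries}

By a \emph{variation of weight $w$} we mean a polarizable variation of rational Hodge structure which admits an integral lattice and has Hodge types $(p,w-p)$ with $0\leq p\leq w$. Its local monodromy is quasi-unipotent.

Let $T$ be a smooth projective variety, $\Delta\subset T$ a simple normal crossing divisor, and $\VV$ a variation on $T\setminus\Delta$. Let $\cV$ be Deligne's extension of the flat bundle, whose residues have eigenvalues in $[0,1)$. The Hodge filtration extends to $\cV$ by subbundles, and we put $E^p:=\mathrm{gr}^p_F\cV$. For a component $C$ of $\Delta$, the limit Hodge filtration on the monodromy eigenspaces attaches an index $p$ to each eigenvalue of the residue. Let $a_p(C)$ be the sum of the eigenvalues of index $p$. We define
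\[ \bar c_1(E^p):=c_1(E^p)+\sum_Ca_p(C)[C]\,,\qquad\lambda(\VV):=\sum_pp\,\bar c_1(E^p)\,. \]
The \emph{Griffiths class} $\lambda(\VV)$ has the following standard properties:
\begin{itemize}
\item We have $\sum_p\bar c_1(E^p)=0$. Thus the coefficient $p$ may be replaced by $p-c$ for any constant $c$.
\item It commutes with pullback by morphisms whose image is not contained in $\Delta$.
\item It is nef. Indeed, on a cover with unipotent local monodromy it becomes $\sum_{p\geq1}c_1(F^p)$. The line bundle $\det F^p$ is the smallest piece of the Hodge filtration of an exterior power of $\VV$, so the semipositivity theorem applies \cite{Kaw}, \cite{FF}.
\end{itemize}
When $T$ is a curve we regard $\lambda(\VV)$ as a number, the \emph{Griffiths degree}. It is called the stable Griffiths height in \cite{Mor}.

\subsection{An upper bound on the line}

For a local system on $\PP^1\setminus\Delta$ with local monodromies $T_s$, we put
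\[ \tau(\VV):=\sum_{s\in\Delta}\rank(T_s-1)\,. \]

\begin{lemma}\label{lem:upper}
A variation $\VV$ of weight $w$ on $\PP^1\setminus\Delta$ satisfies
\[ \lambda(\VV)\leq\frac{(w+1)^2}{8}\,\tau(\VV)\,. \]
\end{lemma}

\begin{proof}
The constant part of $\VV$ is a direct summand and contributes to neither side, so we assume that it is zero. Let $j:\PP^1\setminus\Delta\to\PP^1$ be the inclusion. Then $j_\ast\VV$ has cohomology only in degree $1$.

By Zucker's theorem \cite{Zucker}, see also \cite[Section 2.3]{DS}, this cohomology and its Hodge filtration are computed by the filtered complex $\cV\to\cV'\otimes\Omega^1_{\PP^1}$. Here $\cV\subset\cV'\subset\cV(\Delta)$, and $\cV'/\cV$ is the image of the residues. Let $r_p$ and $\delta_p$ be the rank and the degree of $E^p$, and write $\deg\mathrm{gr}_F^p\cV'=\delta_p+\tau_p$. Then $\sum_p\tau_p=\tau(\VV)$. Every non-zero eigenvalue of index $p$ contributes $1$ to $\tau_p$, so the number $a_p:=\sum_sa_p(s)$ lies in $[0,\tau_p]$.

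Let $h^p:=\dim\mathrm{gr}^p_F\HH^1(\PP^1,j_\ast\VV)$. Riemann--Roch gives
\begin{equation}\label{eq:zucker}
h^p+r_p+r_{p-1}=\delta_{p-1}-\delta_p+\tau_{p-1}\,,\qquad0\leq p\leq w+1\,.
\end{equation}
The left-hand sides are non-negative, and they add up to $\tau(\VV)$. We multiply (\ref{eq:zucker}) by $q(p):=(p-\frac{w+1}{2})^2$ and sum over $p$. Since $q(p+1)-q(p)=2p-w$, we get
\[ \sum_p(2p-w)\delta_p+\sum_pq(p+1)\tau_p\leq\frac{(w+1)^2}{4}\,\tau(\VV)\,. \]
As $(2p-w)a_p\leq q(p+1)\tau_p$, the left-hand side is at least
\[ \sum_p(2p-w)(\delta_p+a_p)=2\lambda(\VV)\,.\qedhere \]
\end{proof}

\subsection{A lower bound on the plane}

Let $D\subset\PP^2$ be a reduced curve with irreducible components $D_j$, and let $\VV$ be a variation of even weight $k=2c$ on $\PP^2\setminus D$.

\begin{definition}
We say that $\VV$ is of \emph{reflection type} if the monodromy around each $D_j$ is an involution whose $(-1)$-eigenspace has type $(c,c)$ in the limit Hodge structure. We denote the dimension of this eigenspace by $r_j$ and put $\delta:=\sum_jr_j\deg D_j$.

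A \emph{good cusp} is an ordinary cusp of $D$ on a component with $r_j=1$, such that the monodromy around this point, in a general line through it, has the eigenvalues $e^{\pm2\pi i/3}$.
\end{definition}

Let $o\in\PP^2$ be a general point and $(\ell_t)_{t\in\PP^1}$ the pencil of lines through $o$. For the lines transversal to $D$, the groups
\[ \WW_t:=\HH^1\big(\ell_t,\,j_\ast(\VV|_{\ell_t\setminus D})\big) \]
form a variation $\WW$ of weight $k+1$.

\begin{proposition}\label{prop:lower}
If $\VV$ is of reflection type and has at least $\kappa$ good cusps, then
\[ \lambda(\WW)\geq\frac{\kappa}{24}-\frac{(k+1)^2+1}{8}\,\delta\,. \]
\end{proposition}

The proof takes up the rest of this section.

\medskip\noindent\textbf{Step one: A semistable model.}
Let $\mathbb{F}\to\PP^1$ be the blow-up of $\PP^2$ at $o$, with exceptional section $e$ and fiber class $f$. We have $\omega_{\mathbb{F}/\PP^1}=-2e-f$. Choose a finite cover $B_1\to\PP^1$, of degree $n_1$, over which $D$ splits into sections $\sigma_i$ of the ruled surface $\mathbb{F}\times_{\PP^1}B_1$. We write $r_i:=r_j$ if $\sigma_i$ lies over $D_j$.

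We now blow up, one after the other, points where at least two of the sections meet, until their strict transforms are disjoint. Each center lies on a section, so it is a smooth point of its fiber. Hence the resulting surface $\cC_1\to B_1$ has reduced nodal fibers, and each blow-up $b$ creates exactly one node. Let $I_b$ be the set of sections through the center of $b$, and put $r(b):=\sum_{i\in I_b}r_i$. Let $E_b$ be the total transform of the exceptional curve. Then
\begin{equation}\label{eq:omega}
\omega_{\cC_1/B_1}=-2e-f+\sum_bE_b\,,\qquad\sum_ir_i\,\sigma_i\cdot\omega_{\cC_1/B_1}=-n_1\delta+\sum_br(b)\,,
\end{equation}
where $e$ and $f$ are pulled back from $\mathbb{F}$.

The vanishing loop of the node created by $b$ encloses, in a nearby fiber, exactly the points of the sections in $I_b$. Let $T_b$ be the monodromy of $\VV$ along this loop. It is a product of monodromies around these points, so
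\begin{equation}\label{eq:rank}
\rank(T_b-1)\leq r(b)\,.
\end{equation}
Write the eigenvalues of $T_b$, with multiplicities, as $e^{-2\pi i\nu}$ with $\nu\in[0,1)$, and define
\[ s(b):=\sum_\nu\nu(1-\nu)\,. \]

Finally, let $B\to B_1$ be a cover of degree $n$ which is totally ramified over every point corresponding to a line not transversal to $D$. We take $n$ so divisible that two conditions hold: the local monodromy of $\WW$ on $B$ is unipotent, and the $n$-th power of the monodromy of $\VV$ around each fiber component of $\cC_1$ is unipotent. Let $\pi:\cC\to B$ be the minimal resolution of $\cC_1\times_{B_1}B$. It replaces each node by a chain of $n-1$ rational curves. The class $\omega:=\omega_{\cC/B}$ is the pullback of $\omega_{\cC_1/B_1}$, and so has degree zero on the curves of these chains. We keep the notation $\sigma_i$ for the sections of $\pi$, and put $\sigma:=\sum_i\sigma_i$.

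\medskip\noindent\textbf{Step two: The Hodge bundles of $\WW$.}
Let $\Delta_B\subset B$ be the set of points corresponding to lines not transversal to $D$, and put $\Delta:=\sigma+\pi^{-1}(\Delta_B)$. Let $\cV$ and $E^p$ be the Deligne extension of $\VV$ on $\cC$ and its Hodge bundles. Let $\cV\subset\cV'\subset\cV(\sigma)$ be the extension in which the residue eigenvalue $1/2$ along the sections is replaced by $-1/2$, and put $E'^p:=\mathrm{gr}^p_F\cV'$. Since $\VV$ is of reflection type,
\begin{equation}\label{eq:same}
E'^p=E^p\qquad\text{for }p\neq c\,.
\end{equation}

The fibers of $\pi$ have genus zero. So for a bundle $F$ on $\cC$, Grothendieck--Riemann--Roch gives
\[ \deg R\pi_\ast F=\ch_2(F)-\tfrac12c_1(F)\cdot\omega\,,\qquad\deg R\pi_\ast(F\otimes\omega)=\ch_2(F)+\tfrac12c_1(F)\cdot\omega\,. \]
We claim that the $p$-th Hodge bundle $E^p_\WW$ of $\WW$ on $B$ has degree
\begin{equation}\label{eq:degW}
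\deg E^p_\WW=\deg R\pi_\ast(E'^{p-1}\otimes\omega)-\deg R\pi_\ast E^p\,.
\end{equation}

We use the following consequence of Saito's theory \cite[3.11]{Saito}, see \cite{Sch}. Take an admissible variation of mixed Hodge structure on the complement of a normal crossing divisor $\Delta$. Then the motivic Chern class of its direct image $Rj_\ast$ is
\[ \Big(\sum_p(-y)^p[E^p]\Big)\cdot\Big(\sum_iy^i[\Omega^i(\log\Delta)]\Big)\,, \]
and motivic Chern classes commute with proper pushforward.

In our case $\Omega^1_\cC(\log\Delta)$ is an extension of $\omega(\sigma)$ by $\pi^\ast\Omega^1_B(\log\Delta_B)$. We push forward by $\pi$ and cancel the factor $1+y[\Omega^1_B(\log\Delta_B)]$. This shows that
\[ [R\pi_\ast E^p]-[R\pi_\ast(E^{p-1}\otimes\omega(\sigma))]\in K_0(B) \]
is the alternating sum of the $p$-th Hodge bundles of the variations $\HH^i(\ell_t\setminus D,\VV)$. Now consider the exact sequence
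\[ 0\to\WW_t\to\HH^1(\ell_t\setminus D,\VV)\to\bigoplus_i\VV_i^+(-1)\to\HH^2(\ell_t,j_\ast\VV)\to0\,, \]
where $\VV_i^+$ denotes the local invariants along $\sigma_i$. The Deligne extension of $\bigoplus_i\VV_i^+$ is $(\cV(\sigma)/\cV')\otimes\omega$. The groups $\HH^0(\ell_t,j_\ast\VV)$ and their duals $\HH^2(\ell_t,j_\ast\VV)$ are constant in $t$, because $\pi_1(\ell_t\setminus D,o)$ surjects onto $\pi_1(\PP^2\setminus D,o)$. Their Hodge bundles thus have degree zero, and (\ref{eq:degW}) follows.

Multiplying (\ref{eq:degW}) by $p-c$, summing over $p$ and using (\ref{eq:same}), we find
\[ nn_1\,\lambda(\WW)=\sum_p(p-c)\,c_1(E^p)\cdot\omega+\ch_2(\cV')+\tfrac12c_1(\cV')\cdot\omega\,. \]
In the first sum we may replace $c_1$ by $\bar c_1$. Indeed, the non-zero residue eigenvalues along the sections have index $c$, and all other non-zero eigenvalues occur along the chains, on which $\omega$ has degree zero. Writing $\lambda_\cC$ for the Griffiths class of $\VV$ on $\cC$, we obtain
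\begin{equation}\label{eq:lambdaW}
nn_1\,\lambda(\WW)=\lambda_\cC\cdot\omega+\ch_2(\cV')+\tfrac12c_1(\cV')\cdot\omega\,.
\end{equation}

\medskip\noindent\textbf{Step three: A residue computation.}
Let $R_C$ be the residue of $\cV'$ along a component $C$ of $\Delta$. By \cite[Appendix B]{EV},
\[ c_1(\cV')=-\sum_C\tr(R_C)[C]\,,\qquad\ch_2(\cV')=\tfrac12\sum_{C,C'}\tr(R_CR_{C'})\;C\cdot C'\,, \]
where for $C\neq C'$ the trace is taken at the point of intersection. The residues along the fiber components coming from $\cC_1$ are nilpotent, and the sections do not meet the chains. So only the individual sections and the individual chains contribute.

The section $\sigma_i$ carries the eigenvalue $-1/2$ with multiplicity $r_i$, and $\sigma_i^2=-\sigma_i\cdot\omega$. Its contribution to $\ch_2(\cV')+\frac12c_1(\cV')\cdot\omega$ is therefore
\[ \frac{r_i}{8}\,\sigma_i^2+\frac{r_i}{4}\,\sigma_i\cdot\omega=\frac{r_i}{8}\,\sigma_i\cdot\omega\,. \]

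Let $C_1,\dots,C_{n-1}$ be the chain over the node created by $b$. It joins two components $C_0$ and $C_n$ with unipotent monodromy. With a suitable orientation, the monodromy around $C_j$ is the product of $T_b^j$ with the monodromy around $C_0$, and these two operators commute. Thus an eigenvalue $e^{-2\pi i\nu}$ of $T_b$ satisfies $n\nu\in\mathbb{Z}$, and it gives along $C_j$ the residue eigenvalue $\{j\nu\}$, the fractional part of $j\nu$. Among the $n$ differences $\{(j+1)\nu\}-\{j\nu\}$, exactly $n\nu$ are equal to $\nu-1$ and the others are equal to $\nu$. Since $C_j^2=-2$, we get
\[ \Big(\sum_{j=1}^{n-1}\{j\nu\}C_j\Big)^2=-\sum_{j=0}^{n-1}\big(\{(j+1)\nu\}-\{j\nu\}\big)^2=-n\,\nu(1-\nu)\,. \]
The chain therefore contributes $-n\,s(b)/2$.

It remains to estimate $\lambda_\cC\cdot\omega$ using (\ref{eq:omega}). The class $\lambda_\cC$ is nef, so it is non-negative on the pullback of each $E_b$. It is zero on the pullback of $e$, along which $\VV$ is constant. On the pullback of $f$ it has degree $nn_1\lambda(\VV|_\ell)$, where $\ell$ is a general line. Inserting all of this into (\ref{eq:lambdaW}) and dividing by $nn_1$ gives
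\begin{equation}\label{eq:sumb}
\lambda(\WW)\geq-\lambda(\VV|_\ell)-\frac{\delta}{8}+\frac1{n_1}\sum_b\Big(\frac{r(b)}{8}-\frac{s(b)}{2}\Big)\,.
\end{equation}

\medskip\noindent\textbf{Step four: The local terms.}
By (\ref{eq:rank}), at most $r(b)$ of the numbers $\nu$ attached to $b$ are non-zero, and each satisfies $\nu(1-\nu)\leq1/4$. Hence every term of the sum in (\ref{eq:sumb}) is non-negative.

Consider a good cusp. As $o$ is general, the line joining it to $o$ is not the cuspidal tangent. Take a point of $B_1$ corresponding to this line, and let $\varepsilon$ be its ramification index over $\PP^1$. The cusp gives two sections with contact order $3\varepsilon/2$ over this point, so $3\varepsilon/2$ blow-ups are needed to separate them. Each of these has $r(b)=2$, and its non-zero numbers $\nu$ are $1/3$ and $2/3$. So each contributes
\[ \frac14-\frac29=\frac1{36}\,. \]
The indices $\varepsilon$ add up to $n_1$. The cusp thus contributes $\frac32\cdot\frac1{36}=\frac1{24}$ to the right-hand side of (\ref{eq:sumb}).

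Finally $\tau(\VV|_\ell)=\delta$, so Lemma \ref{lem:upper} gives $\lambda(\VV|_\ell)\leq(k+1)^2\delta/8$. This proves Proposition \ref{prop:lower}. \qed

\section{The Gauss degree}\label{sec:degree}

\subsection{The polar curve}

We return to the notation of Section \ref{sec:construction}. By (\ref{eq:euler}), the following statement is Theorem \ref{mt:hodge}.

\begin{theorem}\label{thm:hodge}
Suppose that the singularities of $X$ are isolated and log canonical, and put $N:=2\lfloor g/2\rfloor$. Then
\[ X^g+(g-3)d\leq3N^2\big(d+\mu^{(g-1)}\big)+\mu^{(g-1)}+\mu^{(g-2)}\,. \]
\end{theorem}

\noindent\textbf{Step one: Passing to a cover.}
Fix a very ample line bundle $L$ on $A$ whose sections separate $3$-jets at any two distinct points. For an even integer $m>0$, let $X_m$ be the preimage of $X$ under multiplication by $m$. It is an \'etale cover of $X$ of degree $m^{2g}$. The numbers $X^g$, $d$ and $\mu^{(i)}$ are all multiplied by $m^{2g}$ when $X$ is replaced by $X_m$. It is therefore enough to prove the inequality for $X_m$ up to an error $O(m^{2g-2})$.

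From now on we write $X$ for $X_m$, and $\eta$ stands for any quantity that is $O(m^{2g-2})$. The numerical class of $X$ is $m^2$ times a fixed class. Hence $\BO_A(X)$ has a square root, and
\[ X^{g-i}\cdot L^i=\eta\qquad\text{for }i\geq1\,. \]
On $Y$, the classes $H$ and $K_Y$ differ from the pullback of $X$ by divisors lying over $\Sigma$, and $L$ is trivial on those divisors. Thus every intersection number of $H$, $K_Y$ and $L$ which contains a factor $L$ is $\eta$. Every intersection number which contains both $L$ and a component of $Z$ is zero.

\medskip\noindent\textbf{Step two: A general net.}
Let $U\subset\HH^0(A,L)$ be a general subspace of dimension $3$, and $u:A\dashrightarrow\PP^2$ the associated map. For $y\in\PP^2$, let $A_y$ be the common zero locus of the pencil in $U$ corresponding to $y$, and put $X_y:=X\cap A_y$. The usual dimension count for generic projections \cite{Mather} gives the following:
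\begin{enumerate}
\item The base locus of $U$ is smooth, disjoint from $\Sigma$ and transversal to $X$.
\item Away from the base locus, the critical points of $u$ on $A$ and on $X_\sm$ form smooth curves, and the first curve meets $X$ in a finite set. Apart from finitely many cusp points, where the fiber has an $A_2$-singularity, the critical points are folds, where the fiber has a node.
\item If $y$ is the image of a cusp point of $u|_{X_\sm}$, then $A_y$ is smooth and $X_y$ has no other singular point. In particular $y\notin u(\Sigma)$.
\end{enumerate}
Let $\kappa$ be the number of cusp points of $u|_{X_\sm}$. The restriction of $u$ to its critical curve is simply ramified at the cusp points and is an immersion elsewhere. The cusp points map to ordinary cusps of the image curve.

\medskip\noindent\textbf{Step three: Counting the cusps.}
This is the only step in which we use that the singularities are log canonical.

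\begin{lemma}\label{lem:cusps}
We have $\kappa\geq X^g+(g-3)d-\mu^{(g-1)}-\mu^{(g-2)}+\eta$.
\end{lemma}

\begin{proof}
The bundle of $1$-jets of $L$ on $A$ contains $V\otimes L$. Let $\cP$ be the quotient of its pullback to $Y$ by $\BO_Y(-H)\otimes L$. It has rank $g$, it is generated by $\HH^0(A,L)$, and it sits in an exact sequence
\[ 0\to Q\otimes L\to\cP\to L\to0\,. \]
Thus $c_i(\cP)=H^i$ modulo multiples of $L$.

The net defines a section of $\cP\boxtimes\BO(1)$ on $Y\times\PP U$. Let $\Gamma$ be its zero locus. By Bertini's theorem, $\Gamma$ is a smooth curve which meets $Z_\red\times\PP U$ transversally at smooth points. By (1) it avoids the base locus of $U$. Over $X_\sm$ it consists of the pairs $(p,\varphi)$ such that the divisor of $\varphi$ on $X$ is singular at $p$, so there it is the critical curve of $u|_{X_\sm}$.

Let $h$ be the hyperplane class of $\PP U$. Then $[\Gamma]=c_{g-1}(\cP)h+c_{g-2}(\cP)h^2$, and Step one gives
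\begin{equation}\label{eq:Gamma}
h\cdot\Gamma=d+\eta\,,\qquad L\cdot\Gamma=\eta\,.
\end{equation}
In the same way, adjunction gives
\[ \deg\omega_\Gamma=\big(K_Y+c_1(\cP)+(g-3)h\big)\cdot\Gamma=K_Y\cdot H^{g-2}+(g-2)d+\eta\,. \]

By (2), the morphism $u:\Gamma\to\PP^2$ is non-constant on every component. At a point $(p,\varphi)$, its derivative is tangent to the line $\{\varphi=0\}$. The tangent spaces to these lines form a line bundle of class $2L-h$ on $\Gamma$. So the ramification divisor of $u|_\Gamma$ has degree
\begin{equation}\label{eq:ram}
\deg\omega_\Gamma+(2L-h)\cdot\Gamma=K_Y\cdot H^{g-2}+(g-3)d+\eta\,.
\end{equation}
The part of this divisor over $X_\sm$ has degree $\kappa$.

We now compute the part over a point $x\in\Sigma$. The differentials at $x$ of the sections in $U$ that vanish at $x$ span a general plane $\Pi\subset V=\mathfrak{m}_x/\mathfrak{m}_x^2$. For $p\in Z_x$, let $V_p\subset V$ be the kernel of the surjection $V\to\BO_Y(-Z)|_p$. If $p$ lies below a point of $\Gamma$, then $\gamma(p)\subset\Pi$. For fixed $p$, the planes with $\gamma(p)\subset\Pi\subset V_p$ have codimension at least $g-1$ in the Grassmannian, while $p$ varies in dimension $g-2$. As $\Pi$ is general, we have $\Pi\not\subset V_p$ at all points of $\Gamma$ over $x$.

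At these points the maximal ideal of $u(x)$ therefore generates $\BO_Y(-Z)$. So the ramification index of $u|_\Gamma$ there is the local intersection number of $\Gamma$ with $Z$. Hence the part of the ramification divisor over $\Sigma$ has degree
\[ (Z-Z_\red)\cdot\Gamma=(Z-Z_\red)\cdot H^{g-2}\,. \]
Subtracting this from (\ref{eq:ram}), we obtain
\[ \kappa=(K_Y+Z_\red)\cdot H^{g-2}-Z\cdot H^{g-2}+(g-3)d+\eta\,. \]

The exceptional locus of $\rho$ is $Z_\red$, and $X$ is log canonical. Thus $K_Y+Z_\red-\rho^\ast K_X$ is effective. Since $H$ is nef and $K_X=X|_X$, we have
\[ (K_Y+Z_\red)\cdot H^{g-2}\geq\rho^\ast K_X\cdot H^{g-2}=X^g\,. \]
The lemma now follows from (\ref{eq:polar}).
\end{proof}

\medskip\noindent\textbf{Step four: A variation of reflection type.}
Nodes give reflections only when the fibers have even dimension. We therefore put $M:=X$ if $g$ is odd. If $g$ is even, we let $M$ be a double cover of $A$ branched along $X$. In both cases $\dim M=N$. Let $M_y\subset M$ be the preimage of $A_y$. It has even dimension $k:=N-2$.

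Let $D\subset\PP^2$ be the curve $u(\Gamma)$ if $g$ is odd. If $g$ is even, let $D$ be the union of $u(\Gamma)$ with the curve of critical values of $u$ on $A$. Since $Z_x\cdot\Gamma>0$ for $x\in\Sigma$, the curve $D$ contains $u(\Sigma)$. So $M_y$ is smooth for $y\notin D$, and the groups $\HH^k(M_y,\QQ)$ form a variation $\VV$ of weight $k$ on $\PP^2\setminus D$.

By (2), the fiber $M_y$ over a general point of a component of $D$ has only nodes. They come from nodes of $X_y$ or, when $g$ is even, in pairs from nodes of $A_y$ outside $X$. Their vanishing cycles are pairwise orthogonal, have self-intersection $\pm2$, and have type $(k/2,k/2)$ in the limit. By the Picard--Lefschetz formula the monodromy is the product of the reflections in these cycles. Hence $\VV$ is of reflection type, and $r_j$ is the number of nodes. The critical curve of $u$ on $A$ has degree independent of $m$, so (\ref{eq:Gamma}) shows that $\delta=\eta$.

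Let $y$ be the image of one of the $\kappa$ cusp points. By (3), the curve $D$ has an ordinary cusp at $y$, and the only singular point of $M_y$ is of type $A_2$. The intersection matrix of its two vanishing cycles is, up to sign, the Cartan matrix of $A_2$. So they are linearly independent, and the product of the two reflections has the eigenvalues $e^{\pm2\pi i/3}$. Thus $y$ is a good cusp, and Proposition \ref{prop:lower} gives
\begin{equation}\label{eq:low}
\lambda(\WW)\geq\frac{\kappa}{24}+\eta\,.
\end{equation}

\medskip\noindent\textbf{Step five: The singular members of the pencil.}
The lines $\ell_t$ through $o$ correspond to a general pencil in $|L|$. Let $M_t\subset M$ be the preimage of its member with parameter $t$, and let $\tilde M_t$ be the blow-up of $M_t$ along the base locus of $U$. By (1), the varieties $M_t$ and $\tilde M_t$ have the same singularities.

The morphism $\tilde M_t\to\ell_t$ has fibers $M_y$. By its Leray spectral sequence and the local invariant cycle theorem, $\WW$ is a subquotient of the local system $\HH^{k+1}(\tilde M_t,\QQ)$. The general $M_t$ is smooth, and the special ones have isolated hypersurface singularities. Hence $\tau(\WW)$ is at most the sum of the Milnor numbers of all singular points of all $M_t$. These points are the following:
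\begin{itemize}
\item There are $h\cdot\Gamma=d+\eta$ nodes, where a member of the pencil is tangent to $X_\sm$.
\item There is one point over each $x\in\Sigma$. The member through $x$ is smooth there, with general tangent hyperplane. So the Milnor number is $\mu^{(g-1)}(x)$. This holds also for even $g$, since the double cover only adds a square to the equation.
\item If $g$ is even, there are two nodes over each singular point of a member of the pencil on $A$. Their number does not depend on $m$.
\end{itemize}
Thus $\tau(\WW)\leq d+\mu^{(g-1)}+\eta$. As $\WW$ has weight $N-1$, Lemma \ref{lem:upper} gives
\[ \lambda(\WW)\leq\frac{N^2}{8}\big(d+\mu^{(g-1)}\big)+\eta\,. \]
Comparing with (\ref{eq:low}), we find $\kappa\leq3N^2(d+\mu^{(g-1)})+\eta$. Together with Lemma \ref{lem:cusps}, this is the inequality of Theorem \ref{thm:hodge} for $X_m$ up to an error $\eta$. Dividing by $m^{2g}$ and letting $m\to\infty$ completes the proof. \qed

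\subsection{The lower bound}

\begin{theorem}\label{thm:main}
Let $X$ be an ample divisor with isolated log canonical singularities on an abelian variety of dimension $g\geq3$, and put $N:=2\lfloor g/2\rfloor$. Then
\[ X^g\leq(15N^2+11-g)\deg\GG_X\leq16g^2\deg\GG_X\,. \]
This applies to every theta divisor with isolated singularities, with $X^g=g!$.
\end{theorem}

\begin{proof}
The divisor $X$ is connected and normal, hence integral. By Theorem \ref{thm:miyaoka} we have $\mu^{(g-2)}\leq\mu^{(g-1)}\leq4d$. Theorem \ref{thm:hodge} then gives
\[ X^g+(g-3)d\leq15N^2d+8d\,, \]
which is the first inequality. The second holds because $N\leq g$ and $11-g\leq g^2$.

For $g\geq3$, a theta divisor with isolated singularities is normal and connected, hence irreducible. By Ein and Lazarsfeld \cite{EL} it has rational singularities. These are Gorenstein, and therefore canonical.
\end{proof}

\subsection{The Gauss loci}

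\begin{corollary}\label{cor:loci}
Let $g\geq3$. If $d<g!/(15N^2+11-g)$, then $\GG_d\subset\mathcal{N}_1$. This is the case for $d=b_{g-1}$ when $g\geq13$, for $d=2^{g-1}$ when $g\geq9$, and for $d=C^g$ when $g$ is large with respect to $C$.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{thm:main}. For the others we compute
\begin{gather*}
\frac{9!}{16\cdot9^2}=280>2^8\,,\qquad \frac{13!}{15\cdot12^2-2}>2.8\cdot10^6>b_{12}=2704156\,,\\
\frac{14!}{16\cdot14^2}=27799200>b_{13}=10400600\,.
\end{gather*}
When $g$ increases by one, $g!/(16g^2)$ is multiplied by $g^2/(g+1)$. This factor exceeds $4$ for $g\geq5$ and tends to infinity, whereas $b_g/b_{g-1}<4$.
\end{proof}

\begin{corollary}\label{cor:bounded}
For fixed $d$, the pairs $(A,X)$ as in Theorem \ref{thm:main} with $\deg\GG_X\leq d$ form a bounded family.
\end{corollary}

\begin{proof}
By Riemann--Roch and Theorem \ref{thm:main},
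\[ 1\leq h^0(A,\BO_A(X))=\frac{X^g}{g!}\leq\frac{16g^2d}{g!}\,. \]
This leaves finitely many dimensions $g$, and finitely many polarization types for each of them.
\end{proof}

\begin{thebibliography}{vdGK11}

\bibitem[AP92]{AP} A.~Alzati and G.~P.~Pirola, \emph{On the holomorphic length of a complex projective variety}, Arch. Math. 59 (1992).

\bibitem[Chi08]{Chiodo} A.~Chiodo, \emph{Towards an enumerative geometry of the moduli space of twisted curves and $r$th roots}, Compos. Math. 144 (2008).

\bibitem[CGS17]{CGS} G.~Codogni, S.~Grushevsky and E.~Sernesi, \emph{The degree of the Gauss map of the theta divisor}, Algebra Number Theory 11 (2017).

\bibitem[CK22]{CK} G.~Codogni and T.~Kr\"amer, \emph{Semicontinuity of Gauss maps and the Schottky problem}, Math. Ann. 382 (2022).

\bibitem[DS13]{DS} M.~Dettweiler and C.~Sabbah, \emph{Hodge theory of the middle convolution}, Publ. RIMS 49 (2013).

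\bibitem[EL97]{EL} L.~Ein and R.~Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).

\bibitem[EV86]{EV} H.~Esnault and E.~Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. 86 (1986).

\bibitem[FF14]{FF} O.~Fujino and T.~Fujisawa, \emph{Variations of mixed Hodge structure and semipositivity theorems}, Publ. RIMS 50 (2014).

\bibitem[vdGK11]{vdGK} G.~van der Geer and A.~Kouvidakis, \emph{The Hodge bundle on Hurwitz spaces}, Pure Appl. Math. Q. 7 (2011).

\bibitem[GH79]{GH} P.~Griffiths and J.~Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. 12 (1979).

\bibitem[Huh14]{Huh} J.~Huh, \emph{Milnor numbers of projective hypersurfaces with isolated singularities}, Duke Math. J. 163 (2014).

\bibitem[Kaw81]{Kaw} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compos. Math. 43 (1981).

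\bibitem[KKZ11]{KKZ} A.~Kokotov, D.~Korotkin and P.~Zograf, \emph{Isomonodromic tau function on the space of admissible covers}, Adv. Math. 227 (2011).

\bibitem[Lan03]{Langer} A.~Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. 86 (2003).

\bibitem[LW90]{LW} A.~Libgober and J.~Wood, \emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types}, J. Differential Geom. 32 (1990).

\bibitem[Mat73]{Mather} J.~Mather, \emph{Generic projections}, Ann. of Math. 98 (1973).

\bibitem[Miy84]{Miy84} Y.~Miyaoka, \emph{The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. 268 (1984).

\bibitem[Miy08]{Miy08} Y.~Miyaoka, \emph{The orbibundle Miyaoka--Yau--Sakai inequality and an effective Bogomolov--McQuillan theorem}, Publ. RIMS 44 (2008).

\bibitem[Mor22]{Mor} T.~Mordant, \emph{Griffiths heights and pencils of hypersurfaces}, arXiv:2212.11019.

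\bibitem[MP19]{MP} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. 262 (2019).

\bibitem[Par05]{Pardini} R.~Pardini, \emph{The Severi inequality $K^2\geq4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. 159 (2005).

\bibitem[Par26]{Park} S.~G.~Park, \emph{Indeterminacy of period map and Griffiths heights for hypersurfaces}, arXiv:2610.34429.

\bibitem[Pod23]{Pod} C.~Podelski, \emph{The Gauss map for bielliptic Prym varieties}, arXiv preprint, November 2023.

\bibitem[Sai90]{Saito} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[Sch11]{Sch} J.~Sch\"urmann, \emph{Characteristic classes of mixed Hodge modules}, in: Topology of Stratified Spaces, MSRI Publ. 58 (2011).

\bibitem[Tei73]{Tei73} B.~Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).

\bibitem[Tei82]{Tei82} B.~Teissier, \emph{Vari\'et\'es polaires II}, in: Algebraic Geometry (La R\'abida, 1981), Lecture Notes in Math. 961 (1982).

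\bibitem[Ver01]{Verra} A.~Verra, \emph{The degree of the Gauss map for a general Prym theta-divisor}, J. Algebraic Geom. 10 (2001).

\bibitem[Zuc79]{Zucker} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
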